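# Prescribing the stable and unstable Jacobians of an Anosov diffeomorphism of $\mathbb T^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cawley proved that every pair of reduced Hölder cohomology classes over an Anosov diffeomorphism of $\mathbb T^2$ is realized by the unstable and stable Jacobians of a unique invariant $C^{1+\text{Hölder}}$ structure. We prove the realization statement for every Anosov diffeomorphism of every torus $\mathbb T^d$. There is no smallness assumption on the classes and no assumption on the linear part. We also prove that, when $d\ge3$, every pair has uncountably many inequivalent realizations.

## 1. Introduction

Let $L$ be a hyperbolic automorphism of $\mathbb T^d$. Every Anosov diffeomorphism of a torus is bi-Hölder conjugate to such an $L$ [Fr, Ma, KH], so there is no loss in taking $L$ as base point.

The Teichmüller space $\mathcal T(L)$ consists of the pairs $(f,h)$, where $f$ is a $C^{1+\alpha}$ Anosov diffeomorphism for some $\alpha>0$ and $h$ is a homeomorphism with $h\circ f=L\circ h$. Two pairs are identified when $h_2^{-1}h_1$ is a $C^1$ diffeomorphism.

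Let $\mathcal G(L)$ be the space of Hölder functions modulo constants and Hölder coboundaries. It equals $\mathcal G(L^{-1})$. Write $J^uf$ and $J^sf$ for the absolute Jacobians of $f$ along its unstable and stable bundles. Cawley's Bowen–Ruelle–Sinai map is
$$
\mathrm{BRS}:\mathcal T(L)\to\mathcal G(L)\times\mathcal G(L),\qquad
(f,h)\mapsto\big([-\log J^uf\circ h^{-1}],\ [\log J^sf\circ h^{-1}]\big).
$$

### Previous results

Cawley [Ca, Theorem 1] proved that BRS is a bijection when $d=2$. Surjectivity is her contribution. Injectivity is due to de la Llave, Marco and Moriyón; see [Ca, Theorem 3].

Other proofs of realization on $\mathbb T^2$ were given by Farrell–Gogolev [FG] and, in the conservative case, by Kucherenko–Quas [KQ]. Pinto–Rand [PR] treated hyperbolic sets on surfaces. Gu–Shi [GS] recently proved the analogue for transitive Anosov flows on 3-manifolds. By Gogolev–Leguil–Rodriguez Hertz [GLR], the realizing map cannot in general be $C^3$, even on $\mathbb T^2$.

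In all these results the stable and unstable directions are one-dimensional. A measure on a leaf can then be integrated to give a coordinate, and the holonomies are $C^{1+\alpha}$. Neither fact is available in higher dimensions. There, Cawley [Ca, Theorem 5] realizes a cohomology class only by a transverse measure class. To my knowledge, surjectivity of BRS was not known for any $L$ with $d\ge3$.

### New results

Let $P(\varphi)$ denote topological pressure with respect to $L$.

**Theorem A.** *Let $L$ be any hyperbolic automorphism of $\mathbb T^d$, $d\ge2$, and let $\varphi^u,\varphi^s$ be Hölder functions on $\mathbb T^d$. There are $\alpha>0$, a $C^{1+\alpha}$ Anosov diffeomorphism $f$ of $\mathbb T^d$, and a homeomorphism $h$, arbitrarily close to the identity, such that $h\circ f=L\circ h$ and*
$$
-\log J^uf\ \sim\ \varphi^u\circ h-P(\varphi^u),\qquad
\log J^sf\ \sim\ \varphi^s\circ h-P(\varphi^s).
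$$
*Here $\sim$ means equality up to a Hölder coboundary over $f$. In particular, BRS is surjective in every dimension.*

**Theorem B.** *If $d\ge3$, every fibre of BRS contains uncountably many diffeomorphisms, no two of which are $C^1$ conjugate.*

Theorem B contrasts with a result of Gogolev–Rodriguez Hertz [GR]. Near an automorphism of $\mathbb T^3$ with complex eigenvalues, they show that the Jacobians do determine the smooth conjugacy class among sufficiently smooth maps satisfying an open and dense condition.

For the corollaries we use two standard facts [Bo]. First, $-\log J^uf$ has pressure zero, and its unique equilibrium state is the SRB measure. Second, two Hölder potentials have the same equilibrium state exactly when their reduced classes agree.

Write $(f_1,h_1)\approx(f_2,h_2)$ if $h_2^{-1}h_1$ carries the SRB measures of $f_1$ and $f_1^{-1}$ to those of $f_2$ and $f_2^{-1}$, respectively. By these facts, the classes of $\approx$ are the fibres of BRS. Theorem A therefore gives:

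**Corollary C.** *In every dimension, BRS induces a bijection $\mathcal T(L)/{\approx}\ \to\mathcal G(L)\times\mathcal G(L)$.*

For $d=2$ the relation $\approx$ is equality, by de la Llave–Marco–Moriyón, and this is Cawley's main theorem.

**Corollary D.** *For every Hölder $\varphi$ there is $(f,h)\in\mathcal T(L)$ such that $f$ preserves a probability measure with positive Hölder density, and $h$ carries this measure to the equilibrium state of $\varphi$.*

*Proof.* Take $\varphi^u=\varphi^s=\varphi$. Then $\log|\det Df|\sim\log J^uf+\log J^sf\sim0$, which gives the invariant density. The resulting measure is the SRB measure, so it is the equilibrium state of $\varphi\circ h$. ∎

### Method

We smooth the Gibbs measures on the linear leaves by Gaussians, and transport one smoothing to the next by a reverse heat flow. Transport by heat flow is due to Kim–Milman [KM], following Otto–Villani; see also [KP]. The main point here is that, for a suitable anisotropic Gaussian, this transport followed by $L$ is expanding however large the potential is (Lemma 2).

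After a rescaling, the stable and unstable constructions almost decouple and give an approximate solution (Lemma 3). We split the error into a divergence, a coboundary and a slowly varying function (Lemma 4). The divergence is absorbed by changing the map, and the slowly varying function by changing the potential. A fixed point theorem then gives an exact solution.

## 2. Conventions

Write $\mathbb R^d=E^u\oplus E^s$, $z=(x,y)$, $L=A\oplus B$ and $\Gamma=\mathbb Z^d$. Functions on a torus are regarded as periodic functions on $\mathbb R^d$. Fix $\beta\in(0,1)$ with $\varphi^u,\varphi^s\in C^\beta$.

By the real Jordan decomposition, $A=Oe^H$, where $O$ and $H$ commute, $O$ is semisimple with eigenvalues of modulus one, and $H$ has positive real eigenvalues. Starting from an $O$-invariant Euclidean norm $|\cdot|_0$, put $|x|^2=\sum_{j\ge0}|A^{-j}x|_0^2$. Do the same for $B^{-1}$, and declare $E^u\perp E^s$. Then $O$ is orthogonal and
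$$\|A^{-1}\|,\ \|B\|\le\lambda<1.$$
Multiply the norm by a constant so that every point is within $1/3$ of $\Gamma$.

There is an orthogonal $O$-invariant splitting $E^u=E_1\oplus\dots\oplus E_r$ such that
$$
H=H_0+H_1,\qquad H_0|_{E_i}\text{ is a positive scalar},\qquad H_1E_i\subset E_{i+1}\oplus\dots\oplus E_r. \tag{1}
$$
To obtain it, take an eigenspace of $H$ as $E_r$, pass to the quotient, and repeat.

We write $\|g\|_0$ for the supremum norm and $[g]_\alpha$ for the Hölder seminorm on $\mathbb R^d$. Put
$$\|g\|_\alpha=\|g\|_0+[g]_\alpha,\qquad \|g\|_{1+\alpha}=\|g\|_0+\|Dg\|_\alpha .$$
The symbols $O_\alpha(t)$ and $O_{C^1}(t)$ denote functions of norm at most $Ct$ in $C^\alpha$ and $C^1$. The heat semigroup on $\mathbb R^d$ is $T_t=e^{t\Delta}$. The closed unit ball about $x$ in $E^u$ is $U(x)$.

Parameters are chosen in the following order: $\sigma$, then $\alpha$, then $\varepsilon\in(0,1)$, then $N$ and $K\ge1$, and finally a large integer $n$. The first two depend only on $L,\varphi^u,\varphi^s$. **The constants $C,c>0$ never depend on $\varepsilon,N,K,n$.** The meaning of "$n$ large" may depend on all the earlier parameters.

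We describe the unstable constructions, writing $\varphi=\varphi^u$. The stable ones are the same, with $(L^{-1},\varphi^s)$ in place of $(L,\varphi^u)$.

## 3. Measures on the leaves

For a $\Gamma$-periodic Hölder function $\Phi$, let $\operatorname{osc}_\Phi$ be its modulus of continuity, and set
$$\|\Phi\|_D=\|\Phi\|_0+\sum_{j\ge0}\operatorname{osc}_\Phi(\lambda^j),\qquad S_m\Phi=\sum_{j=0}^{m-1}\Phi\circ L^j.$$
We consider a number $P$ and a family $(\mu_y)_{y\in E^s}$ of Radon measures on $E^u$ satisfying:

* **(a)** For $(x_0,y_0)\in\Gamma$, the measure $\mu_{y+y_0}$ is the translate of $\mu_y$ by $x_0$.
* **(b)** $\displaystyle \frac{d\mu_{y'}}{d\mu_y}(w)=\exp\sum_{j\ge0}\big[\Phi(A^jw,B^jy')-\Phi(A^jw,B^jy)\big]$.
* **(c)** $\displaystyle\int g\,d\mu_{By}=\int g(Aw)\,e^{P-\Phi(w,y)}\,d\mu_y(w)$ for $g\in C_c(E^u)$.

We normalize by $\int\chi_0\,d\mu_0=1$, where $\chi_0\in C_c(E^u)$ is fixed, nonnegative, and equal to $1$ on $U(0)$.

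These are the classical leaf measures; compare [Ca, Theorem 5]. We need uniform estimates, so we include a proof. The existence part is Margulis's fixed point argument.

**Lemma 1.** *There is a unique normalized pair $(\mu,P)$ satisfying (a)–(c). It depends continuously on $\Phi$, for the norm $\|\cdot\|_D$ and the vague topology. For all $m\ge0$ and all $x,x',y$,*
$$
\mu_y(A^{-m}U(x'))\le C(1+|x-x'|)^C\,\mu_y(A^{-m}U(x)), \tag{2}
$$
*where $C$ depends only on $L$ and an upper bound for $\|\Phi\|_D$.*

*Proof.* *Masses of balls.* Consider a normalized family satisfying (a) and the following consequence of (b):
$$\mu_{y'}\le e^{\|\Phi\|_D}\mu_y\quad\text{when }|y-y'|\le1. \tag{3}$$
Let $m_0$ be the $\mu_0$-mass of the ball of radius $2/3$ about $0$. Translate any $(x,y)$ by $\Gamma$ to within $1/3$ of the origin. This shows that the ball of radius $1/3$ about $x$ has $\mu_y$-mass at most $Cm_0$, and that $\mu_y(U(x))\ge m_0/C$. A covering argument and the normalization give
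$$C^{-1}\le\mu_y(U(x))\le C\quad\text{for all }x,y. \tag{4}$$

*Existence.* The normalized multiples of $e^{S_m\Phi(w,y)}dw$ satisfy (a) and (3), hence (4). A subsequence converges vaguely to a family satisfying (a) and (b). So the normalized families satisfying (a) and (b), each identified with its member $\mu_0$, form a nonempty convex set. By (4), this set is vaguely compact. It is preserved by the continuous map
$$(\mu_y)\mapsto\text{the normalization of }\big(e^{\Phi(\cdot,y)}(A^{-1})_*\mu_{By}\big).$$
The Schauder–Tychonoff theorem gives a fixed point, and a fixed point satisfies (c).

*Growth.* The oscillation of $S_m\Phi(\cdot,y)$ on $A^{-m}U(x)$ is at most $2\|\Phi\|_D$. Iterating (c) and using (4), we get
$$
C^{-1}\le\frac{\mu_y(A^{-m}U(x))}{\exp\big(S_m\Phi(A^{-m}x,y)-mP\big)}\le C. \tag{5}
$$
Since $\sum_{j\ge0}\operatorname{osc}_\Phi(t\lambda^j)\le C\log(2+t)$, this implies (2).

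*Uniqueness.* Let $(\mu',P')$ be another solution. Cover $E^u$ by unit balls with bounded multiplicity, and apply $A^{-m}$ to this cover. The diameters tend to zero. So for $0\le g\in C_c(E^u)$, (5) gives
$$\int g\,d\mu_0\le Ce^{m(P'-P)}\Big(\int g\,d\mu_0'+o(1)\Big).$$
By symmetry, $P=P'$ and $C^{-1}\mu_0'\le\mu_0\le C\mu_0'$. Let $t$ be maximal with $\mu_0-t\mu_0'\ge0$. If $\mu-t\mu'$ were nonzero, its normalization would be a solution. It would then dominate a positive multiple of $\mu'$, contradicting maximality. Hence $\mu=\mu'$.

*Continuity.* If $\|\Phi_i-\Phi\|_D\to0$, then (4) and (c) show that the corresponding solutions are precompact. Every limit satisfies (a)–(c) for $\Phi$, so uniqueness gives convergence. ∎

### Rescaling

Put $R=A\oplus B^{-1}$ and $\Gamma_n=R^n\Gamma$. Since $R$ commutes with $L$, the map $R^n$ conjugates $L$ on $\mathbb T^d$ to $L$ on $M_n=\mathbb R^d/\Gamma_n$. The same $R$ arises when we start from $L^{-1}$. Define
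$$\delta=n^{-2},\qquad \eta=\varepsilon\delta,\qquad \varphi_n=\varphi\circ R^{-n},\qquad \Phi_n=T_1\varphi_n .$$
Since $\|R^{-n}\|\le\lambda^n$,
$$[\varphi_n]_\beta+\|\Phi_n-\varphi_n\|_\beta+\|D\Phi_n\|_{C^1}\le C\lambda^{n\beta}. \tag{6}$$
For large $n$, the right side is smaller than $\eta$.

Call $\xi\in C^2(M_n)$ *admissible* if $\|\xi\|_0\le2\delta$ and $\|D\xi\|_{C^1}\le\eta$. For admissible $\xi$ set
$$\Phi=\Phi_n+\xi,\qquad\widetilde\Phi=\Phi\circ R^n .$$
Then $\|D\Phi\|_{C^1}\le2\eta$. Also $\|\widetilde\Phi-\varphi\|_0\le3n^{-2}$, and the modulus of continuity of $\widetilde\Phi-\varphi$ at $\lambda^j$ is at most
$$\min\{6n^{-2},\ (\|R\|^n\lambda^j)^\beta\}.$$
Use the first bound for $j\le Cn$ and the second for $j>Cn$. This gives
$$\|\widetilde\Phi-\varphi\|_D\le C/n. \tag{7}$$

Let $(\widetilde\mu,P)$ be the solution for $\widetilde\Phi$, and from now on let $\mu_y=(A^n)_*\widetilde\mu_{B^ny}$. This family satisfies (a)–(c) for $\Gamma_n$ and $\Phi$. By (2) and (7),
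$$\mu_y(U(x'))\le C(1+|x-x'|)^C\mu_y(U(x)), \tag{8}$$
uniformly in $n$ and $\xi$.

## 4. An expanding transport map

For $\sigma\ge2$ put $\sigma_i=\sigma^{3^{i-1}}$, and let $Q$ act on $E_i$ as the scalar $\sigma_i^{-2}$. For $0\le t\le1$ define
$$
k_t(x)=e^{t\operatorname{tr}H}\exp\Big(-\tfrac12\big|Q^{1/2}He^{tH}x\big|^2\Big),\qquad
p_t(x,y)=\int k_t(x-w)\,d\mu_y(w),\qquad p=p_0 .
$$
Let $\mathbb E=\mathbb E_{t,x,y}$ denote expectation in $w$ for the probability measure $k_t(x-w)\,d\mu_y(w)/p_t(x,y)$. Put
$$v_t(x,y)=-\mathbb E[H(x-w)].$$
Both $p_t$ and $v_t$ are $\Gamma_n$-periodic. From $\partial_tk_t=\operatorname{div}(k_tHx)$ we obtain
$$\partial_tp_t+\operatorname{div}_x(p_tv_t)=0. \tag{9}$$
Let $G(x,y)=(G^x(x,y),y)$ be the flow of $\dot x=v_t(x,y)$ from time $0$ to time $1$. Finally, define the $O$-invariant norm $|a|_*^2=\langle QH_0a,a\rangle$.

**Lemma 2.** *One can fix $\sigma$, depending only on $L$ and $\varphi$, so that the following hold for large $n$ and all admissible $\xi$.*

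**(P)** *For $i\le3$, $j\le2$ and $i+j\ge1$, the derivative $D_x^iD_y^j\log p$ is bounded by $C$. If $j\ge1$, it is bounded by $C\eta$. Moreover $p(x+a,y)\le C(1+|a|)^Cp(x,y)$.*

**(G1)** *$G$ is a $C^2$ diffeomorphism, $G-\mathrm{id}$ is periodic, $\|G^{\pm1}-\mathrm{id}\|_{C^2}\le C$, and $\|D_yG^x\|_{C^1}\le C\eta$.*

**(G2)** *$|A\,D_xG^x\,a|_*\ge e^c|a|_*$ for all $a\in E^u$.*

**(G3)** *$\log|\det(A\,D_xG^x)|=P-\Phi+\log p-\log p\circ L\circ G+O_{C^1}(\eta)$.*

*For fixed $n$, the number $P$ and the maps $\log p,G\in C^1$ depend continuously on $\xi\in C^2$.*

*Proof.* *Step 1: covariance bounds.* In Steps 1 and 2, constants are independent of $\sigma$ until $\sigma$ is fixed. Let $\Sigma$ be the covariance matrix of the random vector $b=He^{tH}(x-w)$. We claim that, for large $\sigma$,
$$c\,I\le\Sigma\le C(\log\sigma)\,Q^{-1}. \tag{10}$$

By (8),
$$
\mathbb E\,e^{|Q^{1/2}b|^2/4}
=\frac{\int e^{-|Q^{1/2}b|^2/4}\,d\mu_y}{\int e^{-|Q^{1/2}b|^2/2}\,d\mu_y}
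\le\frac{\sigma^C\mu_y(U(x))}{c\,\mu_y(U(x))}.
$$
Jensen's inequality gives $\mathbb E|Q^{1/2}b|^2\le C\log\sigma$. This proves the upper bound. It also shows that, for large $\sigma$, the set $\mathcal U=\{w:|Q^{1/2}b|\le\sigma\}$ has probability at least $3/4$.

On the $5$-neighbourhood of $\mathcal U$ we have
$$|\nabla_w\log k_t(x-w)|\le C|Qb|\le C\sigma^{-1}|Q^{1/2}b|\le C. \tag{11}$$
Let $e$ be a unit vector, and let $\mathcal S$ be the slab $\{w:|\langle e,w-\mathbb Ew\rangle|\le1\}$. Choose a maximal $1$-separated set $\{w_i\}$ in $\mathcal U\cap\mathcal S$. The balls $U(w_i)$ cover $\mathcal U\cap\mathcal S$. The balls $U(w_i+4e)$ avoid $\mathcal S$ and have bounded overlap. By (8) and (11), the probabilities of $U(w_i)$ and $U(w_i+4e)$ are comparable. Hence
$$\tfrac34\le\operatorname{Prob}(\mathcal U\cap\mathcal S)+\operatorname{Prob}(\mathcal S^c)\le C\operatorname{Prob}(\mathcal S^c).$$
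So $\operatorname{Var}\langle e,w\rangle\ge c$. Since $He^{tH}$ has bounded inverse, the lower bound in (10) follows.

*Step 2: expansion.* Differentiating the expectation that defines $v_t$ gives
$$
D_xv_t\,a=-Ha-\operatorname{Cov}\big(H(x-w),\ \partial_a\log k_t(x-w)\big)=-Ha+e^{-tH}\Sigma QHe^{tH}a .
$$
Let $a(t)\in E^u$ be a tangent vector transported by the flow, and put $\hat a=e^{tH}a(t)$. Then
$$\frac{d\hat a}{dt}=\Sigma QH\hat a.$$
Set $\ell=QH_0\hat a$ and $\ell'=QH_1\hat a$. We have
$$
\frac d{dt}|\hat a|_*^2=2\langle\Sigma\ell,\ell+\ell'\rangle\ge\langle\Sigma\ell,\ell\rangle-\langle\Sigma\ell',\ell'\rangle .
$$
Now $Q^{-1/2}\ell'=Q^{1/2}H_1H_0^{-1}Q^{-1}\ell$. By (1), the nonzero blocks of this matrix map $E_j$ to $E_i$ with $i>j$. Each has norm at most $C\sigma_j^2/\sigma_i\le C/\sigma$. So (10) gives
$$\frac d{dt}|\hat a|_*^2\ge\big(c-C\sigma^{-2}\log\sigma\big)|\ell|^2 .$$
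Fix $\sigma$ so that the coefficient is positive. Then $|\hat a(1)|_*\ge e^c|a(0)|_*$ for a new $c>0$. Since $A\,a(1)=O\,\hat a(1)$, this proves (G2).

*Step 3: derivatives.* Fix $y_0$. By (b), $d\mu_y=e^{\Omega(w,y)}d\mu_{y_0}$. The first two $y$-derivatives of $\Omega$ are bounded by $C\eta$, because $\|D\Phi\|_{C^1}\le2\eta$ and $\|B^j\|\le\lambda^j$. The $x$-derivatives of $k_t$ are polynomials times $k_t$. By (8), each moment $\mathbb E|x-w|^m$ is uniformly bounded.

Differentiating under the integral therefore gives, for $i\le3$ and $j\le2$,
$$
|D_x^iD_y^jp_t|+|D_x^iD_y^j(p_tv_t)|\le
\begin{cases}Cp_t,&j=0,\\ C\eta\,p_t,&j\ge1.\end{cases}
$$
By the quotient rule, $v_t$ is bounded, and the derivative bounds in (P) hold for both $\log p_t$ and $v_t$. The variational equations and Gronwall's inequality give (G1). By (8), $p(x,y)$ is comparable to $\mu_y(U(x))$, which gives the last assertion of (P).

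For fixed $n$, Lemma 1 and the tail bound (8) show that $P$, and pointwise $p_t$ and $v_t$, depend continuously on $\xi$. The derivative bounds upgrade this to continuity in $C^1$. Continuity of $G$ follows.

*Step 4: the Jacobian.* Equation (9) gives $(p_1\circ G)\det D_xG^x=p$. We have $|\det A|\,k_0(Ax)=k_1(x)$, so (c) gives
$$
|\det A|\;p(Lz)=e^{P-\Phi(z)}\,p_1(z)\;\mathbb E_{1,x,y}\big[e^{\Phi(x,y)-\Phi(w,y)}\big].
$$
The function $e^{\Phi(x,y)-\Phi(w,y)}-1$ and its first derivatives in $(x,y)$ are bounded by $C\eta(1+|x-w|)$. As in Step 3, the expectation is therefore $1+O_{C^1}(\eta)$. Evaluate the identity at $G(z)$ and use $\Phi\circ G=\Phi+O_{C^1}(\eta)$. This gives (G3). ∎

## 5. Approximate realization

Let $\mathcal K$ be the set of quadruples $\omega=(\xi^u,\xi^s,Y^u,Y^s)$, where $\xi^u,\xi^s:M_n\to\mathbb R$, $Y^u:M_n\to E^u$ and $Y^s:M_n\to E^s$, such that for both superscripts
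$$\|\xi\|_0\le2\delta,\qquad\|D\xi\|_{1+\alpha}\le\varepsilon\delta,\qquad\|Y\|_{1+\alpha}\le K\delta .$$
This is a compact convex set in the topology of $C^2\times C^2\times C^1\times C^1$. We take $n$ so large that $K\delta\le1/2$.

Lemma 2 applied to $(L,\varphi^u,\xi^u)$ gives a map $G^u$ that changes only $x$. Applied to $(L^{-1},\varphi^s,\xi^s)$, it gives a map $G^s$ that changes only $y$. Define
$$
g^u=G^u\circ(\mathrm{id}+Y^u),\qquad g^s=G^s\circ(\mathrm{id}+Y^s),\qquad f=f_\omega=(g^s)^{-1}\circ L\circ g^u .
$$
Then $f$ is a $C^{1+\alpha}$ diffeomorphism, $f-L$ is periodic, and $\|f-L\|_{C^1}\le C$. The construction is symmetric, since $f^{-1}=(g^u)^{-1}\circ L^{-1}\circ g^s$.

We now fix $\alpha$. Use the norms $|\cdot|_*$ on $E^u$ and $E^s$. By (G1), the Lipschitz constants of $f^{\pm1}$ have a bound $\Lambda>1$ that is independent of $\alpha$. Choose $\lambda_1<1$ larger than $\lambda$ and larger than $e^{-c}$ for both instances of (G2). Choose $\alpha_0\in(0,1)$ with $\Lambda^{\alpha_0}\lambda_1<1$, and put $\alpha=\alpha_0\beta$.

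For an $E^u$-valued field $Y$, write
$$\operatorname{div}_pY=p^{-1}\operatorname{div}_x(pY)=\operatorname{div}_xY+\langle\nabla_x\log p,Y\rangle .$$

**Lemma 3.** *For large $n$ and every $\omega\in\mathcal K$, the map $f$ is Anosov on $M_n$. There is a homeomorphism $h$ with $h\circ f=L\circ h$, with $h-\mathrm{id}$ periodic, and with $\|h-\mathrm{id}\|_0\le C$. For a suitable Hölder metric on the unstable bundle,*
$$
\log J^uf=P-\varphi_n\circ h+\log p-\log p\circ f+\big(\operatorname{div}_pY^u-\xi^u-\mathcal E^u_\omega\big), \tag{12}
$$
*where*
$$\|\mathcal E^u_\omega\|_\alpha\le C_0(\varepsilon\delta+K^2\delta^2). \tag{13}$$
*The constant $C_0\ge1$ is independent of $\varepsilon,K,n$. For fixed $n$, the map $\omega\mapsto\mathcal E^u_\omega$ is continuous into $C^0$. The symmetric statements hold for $f^{-1}$, with an error term $\mathcal E^s_\omega$.*

*Proof.* *Hyperbolicity.* Write
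$$Df=\begin{pmatrix}f_{uu}&f_{us}\\ f_{su}&f_{ss}\end{pmatrix}.$$
The matrices $Dg^u$ and $Dg^s$ are block triangular. Each has one diagonal block equal to the identity, and its off-diagonal block is $O_\alpha(K\delta)$ by (G1). Hence all blocks of $Df$ are bounded in $C^\alpha$, and (G2) gives, for large $n$,
$$
\|f_{uu}^{-1}\|_*\le\lambda_1,\qquad\|f_{ss}\|_*\le\lambda_1,\qquad f_{us},\,f_{su}=O_\alpha(K\delta). \tag{14}
$$
The cone criterion shows that $f$ is Anosov.

Its unstable bundle is the graph of a field of linear maps $\theta(z):E^u\to E^s$. This field is the uniform limit of the iterates of $0$ under the graph transform $\theta\mapsto\theta'$, where
$$\theta'\circ f=(f_{su}+f_{ss}\theta)(f_{uu}+f_{us}\theta)^{-1}.$$
If $\|\theta\|_\alpha\le1$, the right side is $f_{ss}\theta f_{uu}^{-1}+O_\alpha(K\delta)$. Measuring in the norms $|\cdot|_*$, we get
$$
\|\theta'\|_0\le\lambda_1^2\|\theta\|_0+CK\delta,\qquad
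[\theta']_\alpha\le\Lambda^\alpha\lambda_1^2[\theta]_\alpha+C\|\theta\|_0+CK\delta .
$$
Thus the invariant field satisfies $\theta=O_\alpha(K\delta)$. Give the unstable bundle the metric pulled back by projection to $E^u$. Then
$$\log J^uf=\log|\det(f_{uu}+f_{us}\theta)|=\log|\det f_{uu}|+O_\alpha(K^2\delta^2). \tag{15}$$

*The conjugacy.* Write $f-L=(F^u,F^s)$ and use Franks's series
$$
h=\mathrm{id}+\Big(\sum_{j\ge0}A^{-j-1}F^u\circ f^j,\ \ -\sum_{j\ge1}B^{j-1}F^s\circ f^{-j}\Big).
$$
Then $h\circ f=L\circ h$. Since $\lambda\Lambda^{\alpha_0}<1$, we have $\|h-\mathrm{id}\|_{\alpha_0}\le C$. In particular $h$ is onto.

Suppose that $h(z)=h(z')$ in $\mathbb R^d$. Then $f^jz-f^jz'$ is bounded for $j\in\mathbb Z$. For fixed $y$, the first component of $f(\cdot,y)$ is a diffeomorphism of $E^u$, and its inverse is $\lambda_1$-Lipschitz. If $|x-x'|_*\ge|y-y'|_*$, then by (14) the same inequality holds for the images under $f$, and $|x-x'|_*$ grows by a factor at least $\lambda_1^{-1}-CK\delta>1$. Boundedness then forces $z=z'$. In the opposite case, argue with $f^{-1}$. So $h$ is a homeomorphism.

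The bound on $h-\mathrm{id}$ and (6) give
$$\|\varphi_n\circ h-\Phi_n\|_\alpha\le C\lambda^{n\beta}\le C\eta. \tag{16}$$

*The Jacobian.* Drop the superscript on $Y^u$ and $G^u$. Since $g^s$ does not change $x$,
$$f_{uu}(z)=A\,D_xG^x(z+Y(z))\,(I+D_xY(z)).$$
By (G3),
$$
\log|\det f_{uu}|=P-\Phi(z+Y)+\log p(z+Y)-\log p(Lg^uz)+\log\det(I+D_xY)+O_\alpha(\eta).
$$
Here $\Phi(z+Y)=\Phi(z)+O_{C^1}(\eta)$. The points $Lg^uz=g^s(fz)$ and $fz$ differ only in $y$, by a function bounded in $C^1$. So (P) gives
$$\log p(Lg^uz)=\log p(fz)+O_{C^1}(\eta).$$
Finally, Taylor's formula and (P) give
$$\log p(z+Y)+\log\det(I+D_xY)=\log p(z)+\operatorname{div}_pY+O_\alpha(K^2\delta^2).$$
Together with (15) and (16), these identities prove (12) and (13).

By Lemma 2, $f$ depends continuously on $\omega$ in $C^1$. Hence $h$ and $\theta$ depend continuously on $\omega$ in $C^0$. Every term of (12) other than $\mathcal E^u_\omega$ is thus continuous in $\omega$, and so is $\mathcal E^u_\omega$. ∎

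## 6. The linear equation

The next lemma loses no Hölder regularity, and its constants do not depend on the size of the torus.

**Lemma 4.** *Fix $\alpha,\lambda_1\in(0,1)$ and $C_1\ge1$. For each $\varepsilon\in(0,1)$ there are $N\in\mathbb N$, $K\ge1$ and $\nu>0$ with the following property.*

*Let $M$ be the quotient of $E^u\oplus E^s$ by any lattice. Let $f$ be a $C^1$ diffeomorphism of $M$ and let $p\in C^2(M)$ be positive. Assume that*
$$\|Df\|_0\le C_1,\qquad \|D_y(f^N)\|_0\le C_1\lambda_1^N,$$
$$\|D\log p\|_{C^1}\le C_1,\qquad\|D_y\log p\|_0\le\nu,\qquad p(x+a,y)\le C_1(1+|a|)^{C_1}p(x,y).$$
*Then every $\psi\in C^\alpha(M)$ can be written as*
$$\psi=\operatorname{div}_pY-\xi+u\circ f-u,$$
*where $Y$ is $E^u$-valued and*
$$
\|Y\|_{1+\alpha},\ \|u\|_\alpha\le K\|\psi\|_\alpha,\qquad
\|\xi\|_0\le2\|\psi\|_\alpha,\qquad
\|D\xi\|_{1+\alpha}\le\varepsilon\|\psi\|_\alpha .
$$

*Proof.* Assume $\|\psi\|_\alpha\le1$. It suffices to find such a decomposition up to a remainder $\psi'$, with
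$$
\|Y\|_{1+\alpha},\ \|u\|_\alpha\le K/2,\qquad\|\xi\|_0\le1,\qquad\|\psi'\|_\alpha+\|D\xi\|_{1+\alpha}\le\varepsilon/2 . \tag{17}
$$
We then repeat the construction on $\psi'$ and sum geometric series.

We will choose $\rho\in(0,1)$, then $\nu$, and then $N$ with $(C_1\lambda_1^N)^\alpha\le\nu$. Subscripts on constants indicate dependence on these choices.

*Step 1: reduce the variation in $y$.* Put $g=\psi\circ f^N$ and $u=-\sum_{j=0}^{N-1}\psi\circ f^j$. Then $\psi-g=u\circ f-u$, and
$$\|g\|_0\le1,\qquad\|g\|_\alpha+\|u\|_\alpha\le C_N,\qquad|g(x,y)-g(x,y')|\le\nu|y-y'|^\alpha .$$

*Step 2: remove the small scales.* Put $g_0=T_\rho g$. Then $g-g_0=\operatorname{div}_xY_1+r_1$, where
$$Y_1=-\int_0^\rho\nabla_xT_tg\,dt,\qquad r_1=-\int_0^\rho\Delta_yT_tg\,dt .$$
For $1\le j\le3$, the heat kernel estimates are
$$
\|D^jT_tg\|_0\le C\min\{t^{-j/2},\ [g]_\alpha\,t^{(\alpha-j)/2}\},\qquad
\|D^{j-1}D_yT_tg\|_0\le C\nu\,t^{(\alpha-j)/2}.
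$$
The second holds because a $y$-derivative of the kernel has zero integral in $y$.

To estimate Hölder differences of $DY_1$ and $r_1$ between $z$ and $z'$, split the integrals at $t=|z-z'|^2$. For $Y_1$ itself, use $\|\nabla_xT_tg\|_\alpha\le Ct^{-(1+\alpha)/2}$. We obtain
$$\|Y_1\|_{1+\alpha}\le C_N,\qquad\|r_1\|_\alpha\le C\nu,\qquad\|Y_1\|_\alpha\le C\rho^{(1-\alpha)/2}.$$
Consequently
$$\|g-g_0-\operatorname{div}_pY_1\|_\alpha\le C\nu+C\rho^{(1-\alpha)/2}. \tag{18}$$
Also $\|g_0\|_0\le1$, $\|g_0\|_{C^2}\le C_\rho$ and $\|D_yg_0\|_0\le C_\rho\nu$.

*Step 3: average over a large scale in $x$.* Let $\gamma$ be the probability density on $E^u$ proportional to $\exp(-\sqrt{1+\rho^2|a|^2})$. It is even, and $|\nabla\gamma|\le\rho\gamma$. With $*$ denoting convolution in $x$, put
$$q=\frac{\gamma*(pg_0)}{\gamma*p},\qquad g_1=\gamma*q .$$
Direct differentiation gives
$$\|q\|_0\le1,\qquad \|D_xq\|_0\le2\rho,\qquad \|D_yq\|_0\le C_\rho\nu,\qquad\|q\|_{C^2}\le C_\rho.$$
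The same bounds hold for $g_1$.

Suppress the variable $y$. Since $\gamma$ is even and $\gamma*(pg_0)=q\,(\gamma*p)$,
$$
p(g_0-g_1)(x)=\int\gamma(a)\Big[(pg_0)(x)-(pg_0)(x-a)+q(x)p(x-a)-q(x+a)p(x)\Big]da .
$$
Apply the fundamental theorem of calculus to the two differences. This gives $g_0-g_1=\operatorname{div}_pY_2$, where
$$
Y_2(x)=\frac1{p(x)}\int_0^1\!\!\int a\,\gamma(a)\Big[(pg_0)(x-ta)-q(x+ta)\,p(x-a+ta)\Big]da\,dt .
$$
The first two derivatives of $p$ are bounded by $Cp$, the ratios $p(x+a)/p(x)$ grow at most polynomially, and $\gamma$ decays exponentially. Therefore $\|Y_2\|_{C^2}\le C_\rho$.

*Step 4: conclusion.* Put $\xi=-T_1g_1$ and $Y=Y_1+Y_2$. Then $\|\xi\|_0\le1$, and
$$\|D\xi\|_{1+\alpha}+\|g_1+\xi\|_\alpha\le C\|Dg_1\|_0\le C\rho+C_\rho\nu .$$
The remainder is $\psi'=(g-g_0-\operatorname{div}_pY_1)+(g_1+\xi)$. By (18),
$$\|\psi'\|_\alpha+\|D\xi\|_{1+\alpha}\le C\rho^{(1-\alpha)/2}+C_\rho\nu .$$
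Choose $\rho$, and then $\nu$, to make this at most $\varepsilon/2$. Then choose $N$, and finally $K$. This proves (17). ∎

## 7. Proof of Theorem A

Put $\varepsilon=1/(2C_0)$. Choose $C_1$ large enough to accommodate the constants in (P), the bounds on $Df^{\pm1}$, and the equivalence of $|\cdot|$ with $|\cdot|_*$. Let $N,K,\nu$ be given by Lemma 4. Its proof allows a common choice for the unstable and stable problems.

Now take $n$ large. By (14), $\|D_y(f^N)\|_*\le2\lambda_1^N$, since $N$ is fixed and the off-diagonal blocks tend to zero. By (P), $\|D_y\log p\|_0\le\nu$. So Lemma 4 applies to $(f_\omega,p)$ for every $\omega\in\mathcal K$, and symmetrically to $f_\omega^{-1}$. By (13), we may also assume that
$$\|\mathcal E_\omega^u\|_\alpha,\ \|\mathcal E^s_\omega\|_\alpha\le\delta .$$

For $\omega\in\mathcal K$, let $\mathcal F(\omega)$ be the set of $(\hat\xi^u,\hat\xi^s,\hat Y^u,\hat Y^s)\in\mathcal K$ such that
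$$
\mathcal E^u_\omega=\operatorname{div}_p\hat Y^u-\hat\xi^u+u\circ f_\omega-u\quad\text{for some }u\text{ with }\|u\|_\alpha\le K\delta,
$$
and such that the symmetric condition holds for $\mathcal E^s_\omega$. Here $p$ is the density associated with $\omega$.

The set $\mathcal F(\omega)$ is convex, and it is nonempty by Lemma 4. The graph of $\mathcal F$ is closed: $\mathcal E^u_\omega$, $\nabla_x\log p$, $f_\omega$ and their stable counterparts vary continuously in $C^0$, and the functions $u$ lie in a compact subset of $C^0$.

The Kakutani–Fan–Glicksberg theorem [Gl] states that a correspondence with closed graph and nonempty convex values, from a nonempty compact convex subset of a Hausdorff locally convex space to itself, has a fixed point. So there is $\omega\in\mathcal F(\omega)$.

For this $\omega$, the bracket in (12) is a Hölder coboundary. Changing the Hölder metric also changes $\log J^uf$ by a Hölder coboundary. Moreover $-\log J^u(f^{-1})=\log J^sf\circ f^{-1}$. Hence, for some constants $P^u$ and $P^s$,
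$$-\log J^uf\sim\varphi_n^u\circ h-P^u,\qquad\log J^sf\sim\varphi^s_n\circ h-P^s .$$
Both left sides have pressure zero, so $P^u=P(\varphi^u)$ and $P^s=P(\varphi^s)$.

The maps $R^{-n}fR^n$ and $R^{-n}hR^n$ on $\mathbb T^d$ have the required properties. The second is within $C\lambda^n$ of the identity. ∎

## 8. Proof of Theorem B

Replacing $L$ by $L^{-1}$ if necessary, assume that $\dim E^u\ge2$. Fix $\varphi^u$ and $\varphi^s$. We show that, in addition to the Jacobians, we can prescribe the trace of $Df$ on the unstable space at the fixed point $h^{-1}(0)$, anywhere in some interval.

**A limiting map.** By (c), the rescaled measure $\mu_0=(A^n)_*\widetilde\mu_0$ is a constant multiple of
$$\exp\Big(\sum_{j=1}^n\big[\widetilde\Phi(A^{-j}w,0)-\widetilde\Phi(0)\big]\Big)\,d\widetilde\mu_0(w).$$
By (7) and Lemma 1, these measures converge vaguely as $n\to\infty$, for any sequence of admissible $\xi$. The limit $\mu^\infty$ does not depend on the sequence, and it satisfies (8).

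Apply the construction of Section 4 to $\mu^\infty$, obtaining a density $p^\infty$ and a diffeomorphism $G^\infty$ of $E^u$. The tail bound (8) and the derivative bounds in the proof of Lemma 2 show that
$$\nabla_x\log p(x,y)\to\nabla\log p^\infty(x),\qquad G^x(x,y)\to G^\infty(x)$$
locally in $C^1$ on $\mathbb R^d$, uniformly in $\xi$. By (G2), the diffeomorphism $AG^\infty$ is expanding. It therefore has a unique fixed point $x_*$. Let $\mathsf M$ be its derivative there.

**A volume-preserving modification.** Products $WS$, with $W$ antisymmetric and $S$ symmetric, include the matrices $e_ie_j^{\mathsf T}$ and $e_ie_i^{\mathsf T}-e_je_j^{\mathsf T}$ for $i\ne j$, where $(e_i)$ is an orthonormal basis. They therefore span the traceless matrices. We can thus choose $W$ and $S$ so that the analytic function
$$\mathsf t(\tau)=\operatorname{tr}(\mathsf Me^{\tau WS})$$
is nonconstant. Indeed, if $\mathsf M$ is not scalar, arrange that $\operatorname{tr}(\mathsf MWS)\neq0$. If $\mathsf M$ is scalar, take $WS=\operatorname{diag}(1,-1,0,\dots,0)$.

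Choose $\chi_1\in C_c^\infty(E^u)$ equal to $\frac12\langle S(x-x_*),x-x_*\rangle$ near $x_*$. Choose $\chi_2\in C_c^\infty(E^s)$ equal to $1$ near $0$. Put
$$\chi(x,y)=\chi_1(x)\chi_2(\lambda^{n/2}y).$$
Nonzero vectors of $\Gamma_n$ have length at least $c\lambda^{-n}$. So for large $n$ the translates of the support of $\chi$ are disjoint, and we extend $\chi$ periodically. Let $Z^\tau$ be the flow of the $E^u$-valued field
$$X=p^{-1}W\nabla_x(p\chi)=W(\nabla_x\chi+\chi\nabla_x\log p).$$
Since $W$ is antisymmetric, $\operatorname{div}_pX=0$. Thus $Z^\tau$ preserves $p\,dx$ on each leaf. By (P), $\|X\|_{C^2}\le C$ and $\|D_yX\|_{C^1}\le C\eta$.

It follows that $G\circ Z^\tau$ satisfies (G1)–(G3), with new constants, for $0\le\tau\le\tau_1$. Here $\tau_1>0$ is small, depends only on $L$ and $\varphi^u$, and is chosen with $\mathsf t(\tau_1)\ne\mathsf t(0)$. Sections 5 and 7 used only (P), (G1)–(G3) and continuous dependence. They therefore apply with $G^u\circ Z^\tau$ in place of $G^u$, uniformly in $\tau$.

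**Prescribing the trace.** For $(\omega,\tau)\in\mathcal K\times[0,\tau_1]$, let $z_f=h^{-1}(0)\in\mathbb R^d$. This is a fixed point of $f$, and $|z_f|\le C$. The trace of $Df(z_f)$ on the unstable space is
$$\mathsf T(\omega,\tau)=\operatorname{tr}(f_{uu}+f_{us}\theta)(z_f).$$
For fixed $n$, it is continuous in $(\omega,\tau)$.

As $n\to\infty$, the first component of $f$ converges locally in $C^1$, uniformly in $(\omega,\tau)$, to the expanding map $AG^\infty Z_\infty^\tau$. Here $Z_\infty^\tau$ is the flow of $W(\nabla\chi_1+\chi_1\nabla\log p^\infty)$. This field vanishes at $x_*$ and has derivative $WS$ there. So $x_*$ is the unique fixed point of the limiting map, and the derivative at that point is $\mathsf Me^{\tau WS}$. The first coordinate of $z_f$ must therefore tend to $x_*$, and
$$\mathsf T(\omega,\tau)\to\mathsf t(\tau)\quad\text{uniformly in }(\omega,\tau).$$

Suppose that $\mathsf t(0)<\mathsf t(\tau_1)$; the other case is symmetric. Fix any $t_*$ strictly between these values. For large $n$,
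$$\mathsf T(\omega,0)<t_*<\mathsf T(\omega,\tau_1)\quad\text{for all }\omega\in\mathcal K.$$
Extend the correspondence $\mathcal F$ to $\mathcal K\times[0,\tau_1]$ by sending $\tau$ to the point of $[0,\tau_1]$ nearest to $\tau+t_*-\mathsf T(\omega,\tau)$. The fixed point theorem applies again. At a fixed point, $\tau$ cannot be an endpoint, so $\mathsf T(\omega,\tau)=t_*$. The resulting map realizes the given pair of classes, as in Section 7.

Thus one fibre of BRS realizes an interval of traces. Each diffeomorphism has finitely many fixed points, and the set of unstable traces at these points is invariant under $C^1$ conjugacy. Hence the fibre contains uncountably many $C^1$ conjugacy classes. ∎
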